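\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\IE}{\mathbb E}\newcommand{\IP}{\mathbb P}
\newcommand{\IZ}{\mathbb Z}\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}\newcommand{\bB}{\mathbf B}
\DeclareMathOperator{\diam}{diam}\DeclareMathOperator{\dist}{dist}
\renewcommand\Re{\operatorname{Re}}\renewcommand\Im{\operatorname{Im}}
\title{\scshape The optimal rate of convergence of\\ loop-erased random walk to SLE$_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
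\begin{document}
\maketitle

\begin{abstract}
We find the exponent in the rate of convergence of the loop-erased random walk path to radial SLE$_2$. On a lattice of mesh $\delta$, in John domains of bounded perimeter, the two entire curves can be coupled so that their expected uniform distance in the capacity parameterization is at most $\delta^{1/2-o(1)}$. Over this class of domains the exponent $1/2$ is optimal, even for the Hausdorff distance. The proof replaces the lattice path by SLE piece by piece, with an error adapted at each scale to the local width of the slit domain.
\end{abstract}

\tableofcontents

\section{Introduction and Background}

\subsection{Introduction}

The Schramm Loewner evolutions \cite{Sch} describe the scaling limits of many random lattice curves. One of the first cases to be settled was loop-erased random walk (LERW), which Lawler, Schramm and Werner \cite{LSW} showed to converge to radial SLE$_2$. In his 2006 ICM address \cite{ICM}, Schramm asked how fast such convergence takes place.

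The known answers are power laws with small or unspecified exponents. For LERW, Bene\v s, Johansson Viklund and Kozdron \cite{BJK} obtained every exponent below $1/24$ for the driving term. Johansson Viklund \cite{V} deduced the exponent $\frac1{24}\cdot\frac1{41}$ for the curve in smooth domains, and the chordal case is treated in \cite{LV}. Binder and Richards \cite{BR} proved that, under the Kemppainen--Smirnov condition, a power rate for a martingale observable always yields a power rate for the curve, and applied this to percolation. These arguments couple the driving terms by Skorokhod embedding and then compare the curves using the supremum distance between the driving terms. Both steps lose much of the exponent. To our knowledge, the true exponent has not been determined for the curve of any lattice model.

We determine it for LERW. The observable has error $\delta^{1/2}$, and we show that the curve converges with the same exponent. This is an analogue for SLE of the strong approximation theorem of Koml\'os, Major and Tusn\'ady \cite{KMT}.

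Several ingredients come from earlier work. The observable is that of \cite{LSW}. Our coupling is a multiscale form of Lindeberg's replacement method. The comparison of reverse Loewner flows goes back to \cite{V,JRW}, and the restriction $\kappa<8/3$ that we meet also appears in the work of Friz, Tran and Yuan \cite{FTY} on continuity in $\kappa$. The bottleneck estimate develops Schramm's argument for quasi-loops \cite{Sch}. The dimension $5/4$ is due to Kenyon \cite{Ken}, and we recover it from SLE in the manner of Masson \cite{Mas}.

\subsection{The Setup and Assumptions}

A \emph{grid domain} is a bounded simply-connected domain $D\ni0$ whose boundary is a union of edges of $\delta\IZ^2$. Slits are allowed. A \emph{starting edge} $a$ joins $\partial D$ to a vertex $v_0$ that is connected to $0$ by a lattice path in $D$. It determines a prime end.

Run simple random walk from $v_0$, conditioned to hit $0$ before $\partial D$, erase its loops, and attach $a$. Call the resulting curve $\gamma^\delta$. By reversibility of LERW, it has the law of the reversed loop-erasure of a walk from $0$ conditioned to exit through $a$. Let $\gamma$ be radial SLE$_2$ in $D$ from the same prime end to $0$. Both curves are parameterized by capacity $t\in[0,\infty)$.

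\begin{definition}
The class $\mathcal D_J$ consists of the pairs $(D,a)$ such that $B(0,1/J)\subset D\subset B(0,J)$, the length of $\partial D$ is at most $J$, and the \emph{John condition} holds: a crosscut of diameter $r$ separates from $0$ a set of diameter at most $Jr$.
\end{definition}

Examples are lattice polygons, with or without slits, and the usual grid approximations of a smooth domain.

\subsection{Main Theorem and Sketch of Proof}

\begin{theorem}[Main Theorem]\label{main}
\begin{enumerate}
\item[(i)] For every $J$ and $u<1/2$ there is $\delta_0>0$ such that, for $\delta<\delta_0$ and $(D,a)\in\mathcal D_J$, there is a coupling with
\[
\IE\Bigl[\sup_{t\ge0}|\gamma^\delta(t)-\gamma(t)|\Bigr]\le\delta^u .
\]
For fixed $T_0$, the supremum over $[0,T_0]$ obeys the same bound in $L^{5/2}$, with $\delta_0$ depending also on $T_0$.
\item[(ii)] There are $J$ and $c>0$ such that, for every small $\delta$, some $(D,a)\in\mathcal D_J$ has the following property. Under every coupling, the expected Hausdorff distance between $\gamma^\delta$ and $\gamma$ is at least $c\,\delta^{1/2}$.
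\end{enumerate}
\end{theorem}

Thus the largest Wasserstein distance between LERW and SLE$_2$ over $\mathcal D_J$ is $\delta^{1/2+o(1)}$ for large $J$. This holds in the Hausdorff metric, in the metric on curves modulo reparameterization, and in the uniform metric for the capacity parameterization. In the format of \cite{V,BR}, Markov's inequality gives
\[
\IP\Bigl(\sup_{t\le T_0}|\gamma^\delta(t)-\gamma(t)|>\delta^u\Bigr)<\delta^u\qquad\text{for every }u<5/14 .
\]

\begin{remark}
The example in (ii) starts near the tip of a slit. We do not claim that $1/2$ is optimal in each individual domain, or in the last display. The proof does not cover percolation or the other models discussed in \cite{BR}.
\end{remark}

\noindent\emph{Sketch of Proof.} Where the slit domain has width $r$, the observable has relative error $(\delta/r)^{1/2}$ (Section~\ref{sec:obs}). We turn LERW into SLE by a chain of local changes of the driving term, each of this relative size. Every intermediate curve is, up to a bounded density, a lattice path continued by SLE (Section~\ref{sec:drive}).

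A change at width $r$ displaces the curve by about $(\delta r)^{1/2}$. The displacement is multiplied by $\lambda$ if the curve later passes very close to the boundary, and this has probability about $\lambda^{-3}$ (Section~\ref{sec:path}). There are about $r^{-5/4}$ places of width $r$. Since $3>2\cdot\frac54$, the largest displacement comes from $r\asymp1$. The exception would be a narrow passage in front of a wide chamber, and Section~\ref{sec:neck} shows that these are rare enough.

\subsection{Loewner Evolution and Standard Estimates}

\emph{Conventions.} Fix a small $\nu>0$ and put
\[
N=\lfloor\delta^{-\nu}\rfloor,\qquad L=\log^2(1/\delta),\qquad T=\lceil\tfrac12\log(1/\delta)\rceil .
\]
We always take $\delta$ small. Constants in $\lesssim$ and $\asymp$ may depend on $J$, $\nu$ and other fixed parameters. We write $A\preceq B$ if $A\le N^CB$ with an \emph{absolute} exponent $C$, so any fixed power of $L$ is $\preceq1$. It suffices to prove (i) with $\preceq\delta^{1/2}$ in place of $\le\delta^u$. A quantity is \emph{negligible} if it is $O(\delta^n)$ for every $n$.

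For a simple curve from $a$, let $D_t$ be the slit domain and $d_t(z)=\dist(z,\partial D_t)$. We uniformize $D_t\setminus\{0\}$ by the cylinder $\mathbb H/2\pi\IZ$, with $0$ sent to $i\infty$. The maps $g_t$ and the driving term $W$ satisfy
\[
\partial_tg_t=\cot(Z_t/2),\qquad Z_t:=g_t-W_t ,
\]
and SLE$_2$ corresponds to $W=\sqrt2B$. We take $|\Re Z_t|\le\pi$ and set
\[
f_t=Z_t^{-1},\qquad Y_t=\Im Z_t,\qquad S_t=Y_t/|Z_t|,\qquad P_t=-\Im\cot(Z_t/2).
\]
The \emph{height} $Y_t$ is the Green's function with pole at $0$. The function $P_t$ is the Poisson kernel at the tip, and $\partial_tY_t=-P_t$. Under SLE$_2$, $P_t(z)$ is a local martingale. A \emph{half-disc} is a set $\{|Z_t-\xi|<h\}$ with $\xi$ real.

For $y\le1$ we call $f_t(iy)$ the \emph{gate} of height $y$, and we define
\[
r(t,y)=d_t(f_t(iy)),\qquad \bar r(t,y)=\min_{y\le y'\le1}r(t,y'),\qquad \epsilon(t,y)=\bigl(\delta/\bar r(t,y)\bigr)^{1/2}.
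\]
Let $\phi_z$ be a conformal map of the domain onto the unit disk with $\phi_z(z)=0$. The following are standard consequences of the Koebe, Beurling and Gehring--Hayman theorems and of the Loewner equation \cite{Pom,Law}.
\begin{enumerate}
\item[(C1)] $|f_t'(\zeta)|\lesssim d_t(f_t(\zeta))/\Im\zeta$, and the two sides are comparable if $\Im\zeta\le1$. Also $r(t,1)\asymp e^{-t}$, and $r(t,y')\gtrsim(y'/y)^2r(t,y)$ for $y'\le y$. Hence $y'\epsilon(t,y')\lesssim y\,\epsilon(t,y)$.
\item[(C2)] For connected $A\subset D_t$, $\diam\phi_z(A)\lesssim(\diam A/d_t(z))^{1/2}$.
\item[(C3)] For $y\le c$, a crosscut of diameter $\lesssim r(t,y)$ separates $\{|Z_t|\le y\}$ from $0$.
\item[(C4)] Let $y\le1/N$ and $0\le s'-s\le y^2$, and let $W$ oscillate by at most $Ly$ on $[s,s']$. Then $\gamma[s,s']\subset\{|Z_s|\lesssim Ly\}$ and $|Z_{s'}-Z_s|\lesssim Ly$. The numbers $\bar r(s,y)$ and $\bar r(s',y)$ agree up to a factor $L^C$. If $s'-s=y^2$ and $|Z(z)|\preceq y$ at either endpoint, then $\log Y(z)$ drops by at least $N^{-C}$.
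\item[(C5)] Brownian motion in $D_t$ started at $z$ hits any given path from the tip to $0$ with probability $\gtrsim S_t(z)$.
\end{enumerate}

Let $G$ be the Green's function of simple random walk in a grid domain. We use three facts about the walk, all uniform over grid domains.
\begin{enumerate}
\item[(R1)] (Beurling estimate \cite{LL}.) The walk crosses an annulus of radii $\delta\le r<R$, in either direction, avoiding a given lattice path across it, with probability $\lesssim(r/R)^{1/2}$.
\item[(R2)] As $d(z)/\delta\to\infty$, the image under $\phi_z$ of the walk from $z$, stopped at the boundary, converges modulo reparameterization to Brownian motion stopped at the unit circle. This follows from Donsker's theorem, (R1) and (C2).
\item[(R3)] (\cite[Proposition 2.2]{LSW}.) As $d(z)/\delta\to\infty$, the ratio of the probabilities of exiting through a given edge from $x$ and from $z$ tends to the corresponding ratio of Poisson kernels. This is uniform in the edge, and in $x$ at bounded hyperbolic distance from $z$.
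\end{enumerate}

\begin{lemma}[Carleson estimate]\label{carleson}
For $c>0$ there is $K$ such that $G(o,x)\le KG(o,z)$ whenever $d(z)\ge K\delta$ and $|\phi_z(x)-\phi_z(o)|\ge c$.
\end{lemma}

\begin{proof}
By the maximum principle, there is a lattice path from $x$ to $o$ on which $G(o,\cdot)\ge G(o,x)$. Its image under $\phi_z$ has diameter at least $c$. So one of finitely many fixed curves from the center, made of radii and circular arcs, has the property that every path close to it meets this image. By (R2), the walk from $z$ hits the lattice path with probability bounded below. Now use that $G(o,\cdot)$ is superharmonic.
\end{proof}

\begin{lemma}[Boundary estimates for SLE$_2$]\label{hit}
Let $H=\{|Z_0-\xi|<h\}$ and $y\le1$. For radial SLE$_2$ in any domain,
\[
\IP(\gamma\cap H\ne\emptyset)\lesssim(h/|\xi|)^3,\qquad
\IP(\gamma[y^2,\infty)\cap H\ne\emptyset)\lesssim(h/y)^3 .
\]
After reaching $B(0,r)$, the curve leaves $B(0,R)$ with probability $\lesssim(r/R)^{3/2}$.
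\end{lemma}

\begin{proof}
Field and Lawler \cite[Proposition 3.2]{FL} show that SLE$_2$ hits a family of crosscuts with probability at most $C(\sum_j\mathcal E_j)^3$. Here $\mathcal E_j$ is the Brownian excursion measure between the $j$th crosscut and any fixed path from the starting point to the target. This gives the first bound.

For the second we may assume $|\xi|,h\le cy$ with $c$ small. By time $y^2$ the curve has left the concentric half-disc of radius $10cy$. At the exit time, apply their estimate to the crosscuts on $\partial H$, with a path lying outside the larger half-disc. By \cite[Lemma 3.3]{FL}, $\sum_j\mathcal E_j$ is at most twice the excursion measure between the two circles, which is $O(h/y)$. The last assertion is \cite[Proposition 3.5]{FL}.
\end{proof}

\section{The Martingale Observable}\label{sec:obs}

Let $W$ be the driving term of $\gamma^\delta$. Let $v_t$ be the end of the edge being traced just after time $t$, and let $\cF_t$ be generated by the path up to $v_t$. Let $G_t$ be the Green's function of the domain slit by the completed edges, and put
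\[
P^\delta_t(z)=G_t(v_t,z)/G_t(v_t,0).
\]
Given $\cF_t$, the path from $v_t$ is LERW in that domain \cite{LSW}. In particular, each vertex is chosen among the neighbours of the previous one with probability proportional to the Green's function to $0$. It follows that $P^\delta_t(z)$ is a supermartingale, and a martingale as long as $z$ is neither hit nor cut off from $0$.

\begin{proposition}\label{obs}
Fix $b$. Let $\delta^b\le y\le1/N$ and $\epsilon:=\epsilon(t,y)\le N^{-2}$. For every vertex $z$ with $|Z_t(z)-iy|\le y/2$,
\[
|P^\delta_t(z)-P_t(z)|\preceq\epsilon/y .
\]
\end{proposition}

\begin{proof}
By (C2), the current edge has diameter $O(\epsilon y)$ in the coordinate $Z$. By the Loewner equation we may therefore assume that $t$ is a vertex time, and we drop it from the notation. Put $y_0=N\epsilon y$. By (C1), $r(y')\gtrsim N^2\delta$ for $y_0\le y'\le1$.

\emph{Step 1: a rough bound.} Apply (R3) successively at the gates of heights $1,\frac12,\frac14,\dots$. There are $O(\log1/\delta)$ applications, each with a loss $1+o(1)$. Hence $P^\delta\le N/y'$ at the gate of height $y'\ge y_0$, and Lemma~\ref{carleson} gives $P^\delta\preceq1/y'$ on $\{|Z|\ge y'/4\}$. By (C2), a walk from $\{|Z|\ge y'/2\}$ must travel a distance $\gtrsim r(y')$ to leave that set. So (R1) gives
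\begin{equation}\label{rough}
P^\delta(x)\preceq\frac1{y'}\min\Bigl(1,\frac{d(x)}{r(y')}\Bigr)^{1/2},\qquad |Z(x)|\ge y'/2 .
\end{equation}

\emph{Step 2: a test function.} Let $G^c(z,x)\sim-\log|z-x|$ be the continuum Green's function, and put $H=G^c(z,\cdot)-P(z)Y$. The normal derivative of $H$ vanishes at the tip. By reflection, outside the discs $B(z,d(z)/4)$ and $B(0,d(0)/4)$,
\[
|H(x)|\lesssim \frac{Y(x)}y\min\Bigl(1,\frac{|Z(x)|}y\Bigr)=:\bar H(x).
\]
Multiply $H$ by a smooth function of $|Z|/y_0$ that vanishes for $|Z|\le y_0/2$ and equals $1$ for $|Z|\ge y_0$. In the two discs, use a cutoff to replace the logarithm by the potential kernel of the walk. After normalization the two differ by $O(\delta^2/|x|^2)$ \cite{LL}. Call the result $\hat H$.

It vanishes on the boundary and at $v_t$, so $\sum_xP^\delta(x)\Delta\hat H(x)=0$, where $\Delta$ is the generator of the walk. The poles contribute $-\frac\pi2(P^\delta(z)-P(z))$. The remaining terms in the two discs total $\preceq\delta/(y\,\bar r(y))\le\epsilon/y$. Elsewhere, Taylor's theorem and interior estimates give
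\begin{equation}\label{lap}
|\Delta\hat H(x)|\lesssim\Bigl(\frac\delta{d(x)}\Bigr)^4\bar H(x)+\Bigl(\frac\delta{d(x)}\Bigr)^2\frac{Y(x)^2}{y^2}\,\mathbf 1_{\{|Z(x)|\asymp y_0\}} .
\end{equation}
When $d(x)\asymp\delta$ this is immediate, because an edge between interior vertices has bounded hyperbolic length.

\emph{Step 3: summation.} The sum of $(\delta/d)^2Y^2$ over $\{|Z|\asymp y_0\}$ is $\lesssim\int|Z'|^2\lesssim y_0^2$. So the second term of \eqref{lap} contributes $\preceq y_0/y^2\preceq\epsilon/y$.

For the first term, fix dyadic $y'$ and $\ell$, and consider the vertices with $\min(|Z|,1)\asymp y'$ and $d\asymp\ell$. Brownian motion from $0$ reaches this region with probability $\lesssim y'$, and then spends expected time $\lesssim\ell^2$ within distance $O(\ell)$ of the boundary. Hence the sum of $Y$ over these vertices is $\lesssim y'(\ell/\delta)^2$. By \eqref{rough} and (C1), their contribution is
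\[
\preceq\frac1y\Bigl(\frac\delta\ell\Bigr)^{3/2}\Bigl(\frac\delta{r(y')}\Bigr)^{1/2}\min\Bigl(1,\frac{y'}y\Bigr)\lesssim\frac\epsilon y\Bigl(\frac\delta\ell\Bigr)^{3/2}.
\]
Sum over $\ell\ge\delta$ and over the $O(\log1/\delta)$ values of $y'$.
\end{proof}

The \emph{hybrid} at time $s$ is the driving term that equals $W$ up to time $s$ and continues with the increments of an independent $\sqrt2B$. Its law is denoted by $\cH_s$. Its curve is LERW continued by SLE$_2$.

\begin{lemma}\label{tame}
There is $b_0$ such that, with probability at least $1-\delta^{10}$,
\begin{equation}\label{eq:tame}
|Z_t(z)|\ge(\delta\,d_t(z))^{b_0}\qquad\text{for all }z\in D_t,\ t\le T .
\end{equation}
Call the path \emph{tame up to time $s$} if this holds for $t\le s$. For every $n$ there is $b$ such that, given a tame past, the hybrid at time $s$ satisfies
\begin{equation}\label{holder}
r(t,y)\le y^{1/b}/\delta\qquad\text{for all }t\le T,\ y\le1
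\end{equation}
with probability at least $1-\delta^n$.
\end{lemma}

\begin{proof}
Take a large constant $K$ and a gate $z$ with $d_0(z)\asymp K\delta$. By the John condition, a lattice path from $v_0$ to $0$ leaves the corresponding half-disc in $O(1)$ steps. So Lemma~\ref{carleson} gives $G_0(v_0,z)\gtrsim1$. The geodesic from $z$ to $0$ has hyperbolic length $O(\log1/\delta)$, and Harnack's inequality gives $G_0(v_0,0)\ge\delta^C$. By the maximal inequality and a union bound over vertices, with probability $1-\delta^{10}$ we have $P^\delta_t\le\delta^{-C}$ everywhere and at all times. Evaluating at $v_t$ gives $G_t(v_t,0)\ge\delta^C$.

In any grid domain, the walk from a vertex $x$ is killed before its height exceeds $CY(x)$ with probability bounded below. This follows from (R2) if $d(x)/\delta$ is large, and otherwise by forcing $O(1)$ steps. Iterating, $G(x,0)\lesssim Y(x)^c\log(1/\delta)$ for $Y(x)\le1$. Thus each new vertex has height at least $\delta^C$. Within distance $\delta/4$ of the tip the boundary consists of lattice segments. By Harnack's inequality there, for $\varrho\le\delta/4$ the half-disc $\{|Z_t|\le(\delta\varrho)^C\}$ lies within distance $\varrho$ of the tip. This proves \eqref{eq:tame}.

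Now let the past be tame, so that $P_s(z)\lesssim(\delta d_s(z))^{-b_0}$. For each dyadic $R$, take a net of mesh $R/100$ in $\{d_s\ge R/2\}$. Since $P_t(z)$ is a positive supermartingale, for large $b$ all net points satisfy $\sup_{t\ge s}P_t\le(\delta R)^{-b}$ with probability $1-\delta^n$. Next to a gate with $r(t,y)\asymp R$ there is a net point with $P_t\gtrsim1/y$. This gives \eqref{holder}, after increasing $b$.
\end{proof}

\section{Coupling of the Driving Term}\label{sec:drive}

For probability measures, write $\mu\sim_\alpha\mu'$ if $\mu$ differs negligibly in total variation from $F\mu'$ for some function $F$ with $|F-1|\le\alpha$. This relation is preserved when the same Markov kernel is applied to both sides.

\subsection{Key Estimate}

\begin{proposition}\label{key}
There is an absolute constant $C_0$ with the following property. Fix $b$, and suppose that $\delta^b\le y\le N^{-2}$ and $\epsilon:=\epsilon(s,y)\le N^{-C_0}$. Conditionally on $\cF_s$:
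\begin{enumerate}
\item[(a)] $W$ oscillates by at most $Ly$ on $[s,s+y^2]$, outside an event of negligible probability;
\item[(b)] the increment over $[s,s+Ny^2]$ has laws $\mu$ under $\cH_{s+y^2}$ and $\mu'$ under $\cH_s$ satisfying $\mu\sim_\alpha\mu'$, with $\alpha=N^{C_0}\epsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\tau^*$ be the first time that $|W-W_s|=Ly/2$, or $s+y^2$ if that is earlier. After $\tau^*$, replace $W$ by a Brownian continuation. It suffices to treat the modified process. Put $\omega=N^C\epsilon y$, with $C$ a large absolute constant, and take $C_0>C$.

\emph{Step 1: two moments at every scale.} Let $h\in[\omega,y]$. Let $s\le\sigma\le\tau\le\sigma+h^2$ be stopping times such that $|W-W_\sigma|\le Lh$ on $[\sigma,\tau]$. Write $\Delta W=W_\tau-W_\sigma$. We claim that
\begin{equation}\label{two}
\bigl|\IE[e^{\tau-\sigma}\sin\Delta W\mid\cF_\sigma]\bigr|\le\omega,\qquad
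\bigl|\IE[e^{\tau-\sigma}\cos\Delta W-1\mid\cF_\sigma]\bigr|\le\omega h .
\end{equation}
Since $e^{t+iW_t}$ is a martingale after $\tau^*$, we may assume $\tau\le\tau^*$.

Regard $F=\IE[\cot(Z_\tau/2)\mid\cF_\sigma]-\cot(Z_\sigma/2)$ as a function of $\zeta=Z_\sigma$. By reflection it is holomorphic on $\mathbb C/2\pi\IZ$ outside the disc $|\zeta|\le CLh$, and $|F'|\le\delta^{-O(1)}$ there. By (C1) and (C4), $\epsilon(\cdot,Nh)\le L^C\epsilon y/h\le N^{-2}$ at both times. Apply Proposition~\ref{obs} at $\sigma$ and at $\tau$, with optional stopping for $P^\delta$. This gives $|\Im F|\le\beta$ on $B(iNh,Nh/4)$, with $\beta\preceq\epsilon y/h^2$; the interpolation between vertices costs less than $\beta$. So $|F'|\lesssim\beta/(Nh)$ on $B(iNh,Nh/8)$.

From the circle $|\zeta|=Nh$, Brownian motion hits the disc $|\zeta|\le CLh$ before $B(iNh,Nh/8)$ with probability $O(1/\log N)$. As $\delta^{-O(1)/\log N}\lesssim1$, the two-constants theorem extends the bound on $F'$ to the whole circle. Expanding $F$ at $\pm i\infty$ gives
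\[
\oint_{|\zeta|=Nh}F\,d\zeta=0,\qquad
\oint_{|\zeta|=Nh}F(\zeta)e^{\pm i\zeta}\,d\zeta=4\pi i\,\IE[e^{\tau-\sigma\pm i\Delta W}-1\mid\cF_\sigma].
\]
On the circle, $F$ is a constant plus $O(\beta)$. Integrating it against $\sin\zeta$ and $\cos\zeta-1$ proves \eqref{two}.

\emph{Step 2: oscillation.} Stop when $\tau-\sigma=h^2$ or $|\Delta W|=10h$. The second bound in \eqref{two} gives $\IE[(\Delta W)^2\mid\cF_\sigma]\le5h^2$. So $W$ moves by $10h$ within time $h^2$ with conditional probability at most $1/20$. By iteration, its oscillation over time $h^2$ has exponential tails on the scale $h$. This proves (a). It also shows that \eqref{two} holds for $\tau=\sigma+h^2$, up to a negligible error.

\emph{Step 3: higher moments.} Define polynomials $h_n$ by $e^{\lambda w-\lambda^2\ell}=\sum_n\lambda^nh_n(w,\ell)/n!$. For $\ell=2^{-j}y^2\ge\omega^2$, let $m_n(\ell)$ be the supremum over deterministic $\sigma$ of
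\[
\ell^{-(n-1)/2}\,\bigl\|\IE[h_n(W_{\sigma+\ell}-W_\sigma,\ell)\mid\cF_\sigma]\bigr\|_\infty ,
\]
and let $m_n=\max_\ell m_n(\ell)$. Split the interval in half, use
\[
h_n(w+w',\ell+\ell')=\sum_k\tbinom nk h_k(w,\ell)\,h_{n-k}(w',\ell'),
\]
and condition at the midpoint. By Step 2,
\[
m_n(\ell)\le2^{(3-n)/2}m_n(\ell/2)+C_nL^n\max_{1\le k<n}m_k .
\]
At the smallest scale, $m_n(\ell)\le C_nL^n\omega$. There are $O(\log1/\delta)$ scales, so induction gives $m_n\le L^{C_n}(\omega+m_1+m_2)$ for $n\ge3$.

Next insert $e^{\ell+iw}=\sum_ni^nh_n(w,\ell)/n!$ in \eqref{two}, and truncate at a fixed large order $n_0$. This gives
\[
m_1+m_2\lesssim\omega+y^2\max_{3\le n\le n_0}m_n .
\]
As $y\le N^{-2}$, the last term can be absorbed. Hence $m_n\le L^{C_n}\omega$ for all $n\ge1$.

\emph{Step 4: densities.} Let $p_t$ be the density of $\sqrt2B_t$. Then
\[
p_{(N-1)y^2}(x-w)=\sum_{n\ge0}\frac{h_n(w,y^2)}{n!}\,(-\partial_x)^np_{Ny^2}(x).
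\]
For $|w|\le Ly$ and $|x|\le L\sqrt Ny$, Cauchy's estimate bounds the $n$th term by $C(CL^2/\sqrt N)^np_{Ny^2}(x)$. So the terms beyond a fixed order total at most $\delta\,p_{Ny^2}(x)$. Put $w=W_{s+y^2}-W_s$ and take expectations. By Step 3, the remaining terms with $n\ge1$ total at most $L^{O(1)}(\omega/y)\,p_{Ny^2}(x)$. The excluded values of $w$ and $x$ have negligible probability. This proves (b).
\end{proof}

\begin{lemma}\label{transport}
Let $\mu'$ be the law of $\sqrt2B$ on an interval, and let $\mu\sim_\alpha\mu'$ with $\alpha\le1/4$. Then $\mu$ and $\mu'$ can be coupled so that, outside a negligible event, the difference $\psi$ of the paths satisfies $\int\psi'^2\le C\alpha^2$. The same holds with $\mu'$ replaced by the mixture of Brownian bridges whose endpoint has the same law as under $\mu$. In that case $\psi$ vanishes at both ends.
\end{lemma}

\begin{proof}
Let $\Phi$ be the normal distribution function, and let $A$ be a closed set with $\mu'(A)=\Phi(x)$. Up to a negligible error,
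\[
\mu(A)\le\Phi(x)+\alpha\min(\Phi(x),1-\Phi(x))\le\Phi(x+C\alpha).
\]
By the Gaussian isoperimetric inequality \cite{Bor}, the right side is at most the $\mu'$-measure of the Cameron--Martin $C\alpha$-neighbourhood of $A$. By Strassen's theorem \cite{Str}, this inequality for all closed $A$ is equivalent to the existence of the coupling.

For the second statement, condition on the endpoint. The conditional density with respect to the bridge is within $3\alpha$ of $1$, up to an error of negligible mean. Apply the same inequality to each bridge, integrate over the endpoint, and use Strassen's theorem.
\end{proof}

\subsection{The Chain of Hybrids}

Put $\ell_m=N^{-2m}$. A \emph{block} of level $m\ge2$ is an interval $I=[s,s']\subset[0,T]$ with $s\in\ell_m\IZ$ and $s'=s+\ell_m$. Its \emph{window} is $[s,s+N\ell_m]$, and its children are the blocks of level $m+1$ inside it. The intervals $[n,n+1]$ are also blocks, called \emph{roots}. A root has window $[n,n+2]$ and children of level $2$. The window of a child lies in that of its parent. We write $y_I=|I|^{1/2}$ and $\epsilon_I=\epsilon(s,y_I)$.

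Roots are \emph{active} and \emph{split}. The children of a split block are active. An active block other than a root is split if $\epsilon_I\le N^{-C_0-5}$ and the path is tame up to time $s$; otherwise it is a \emph{leaf}. All of this is determined by $W$ on $[0,s]$. By \eqref{eq:tame}, split blocks have $y_I\ge\delta^{2b_0}$, so the number of levels is bounded in terms of $\nu$.

Start with a sample of $\cH_T$ and process the roots from last to first. To \emph{process} a leaf, replace the path on its window by a Brownian bridge with the same endpoints. To process a split block, process its children from last to first, and then make a \emph{correction} on its window, defined below. Let $X_I^+$, $X^0_I$ and $X_I^-$ be the paths before processing $I$, before its correction, and after processing it.

\begin{proposition}\label{chain}
The corrections can be chosen so that the final path has law $\cH_0$ and the following hold.
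\begin{enumerate}
\item[(a)] $X_I^+$ agrees with $W$ up to time $s'$, and $X_I^0$, $X_I^-$ agree with $W$ up to time $s$. On the event that $I$ is active, the law of $X_I^+$ is $\lesssim\cH_{s'}$ and those of $X_I^0$, $X_I^-$ are $\lesssim\cH_s$, up to negligible errors.
\item[(b)] Suppose the path is tame up to time $T$, and exclude a negligible event. For split $I$, the function $\psi=X_I^--X_I^0$ satisfies
\[
|\psi(t)-\psi(u)|\preceq\epsilon_I\sqrt{|t-u|}.
\]
For active $I$ other than a root, $X_I^--X_I^+$ vanishes outside the window and is $\preceq\epsilon_Iy_I$.
\end{enumerate}
\end{proposition}

\begin{proof}
We show by induction, from the finest level, that processing an active non-root block with $\epsilon_I\le N^{-C_0}$ has the following effect, given the past at time $s$. Up to a negligible error, it carries $\cH_{s'}$ to the law $\cH_I^\circ$ which has the same value at the end of the window, is a Brownian bridge on the window, and is Brownian afterwards. This is clear for a leaf. By Proposition~\ref{key}(b),
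\[
\cH_I^\circ\sim_\alpha\cH_s,\qquad\alpha=N^{C_0}\epsilon_I .
\]

Let $I$ be split. By Proposition~\ref{key}(a), (C1) and (C4), outside a negligible event its children $I'$ satisfy
\begin{equation}\label{child}
\epsilon_{I'}y_{I'}\le L^C\epsilon_Iy_I .
\end{equation}
In particular $\epsilon_{I'}\le N^2\epsilon_I$. Processing a child is a Markov kernel. It carries the hybrid at the child's right endpoint to a law that is $\sim_\alpha$ the hybrid at its left endpoint, with $\alpha=N^{C_0+2}\epsilon_I\le N^{-3}$. Composing the $N^2$ kernels carries $\cH_{s'}$ to a law $\mu$ with
\[
\mu\sim_{\alpha'}\cH_s,\qquad\alpha'=2N^{C_0+4}\epsilon_I\le2/N .
\]
Nothing has changed from the end of the window of $I$ onwards. Define the correction as the kernel of the coupling of $\mu$ with $\cH_I^\circ$ given by the second part of Lemma~\ref{transport}. There are only finitely many pasts, so no measurability question arises. This completes the induction.

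For the root $[n,n+1]$ we have $\epsilon_I\asymp(\delta e^n)^{1/2}\lesssim\delta^{1/4}$. The same argument applies with $\alpha'\preceq\epsilon_I$. Here we use the first part of Lemma~\ref{transport} and keep the increments after time $n+2$. Processing the root thus carries $\cH_{n+1}$ exactly to $\cH_n$.

While the children of a block are processed, the density with respect to the current hybrid grows by a factor at most $2$. Since the number of levels is bounded, (a) follows.

The first claim in (b) is the Cauchy--Schwarz inequality. It shows that a correction at a non-root block $I'$ is $\preceq\epsilon_{I'}y_{I'}$. The same is true of the replacement at a leaf, since $\epsilon_{I'}>N^{-C_0-5}$ there. At each level, a given time lies in at most $N+1$ windows. Iterating \eqref{child} proves the second claim.
\end{proof}

\section{From Driving Terms to Paths}\label{sec:path}

From now on we work on the event that the path is tame up to time $T$ and that all the paths in Proposition~\ref{chain} satisfy \eqref{holder}. There are only polynomially many blocks, so by Lemma~\ref{tame} the complement has probability $O(\delta^{10})$ for a suitable $b$. We also discard the negligible event that $W$ on an active block, or a Brownian part of one of these paths on an interval of length at least $\delta^{C}$, oscillates by more than $L$ times the square root of the length. The discarded events do not affect the theorem, since $D$ is bounded.

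Choose a fixed level $M$, finer than all blocks, and put $y_*=4N^{-M}$. By \eqref{holder} we can take $M$ so large that the geodesic from $\gamma(t)$ to $f_t(iy_*)$ always has length at most $\delta$.

\subsection{The Derivative Functional}

We say that $\gamma(t)$ lies \emph{under} $z\in D_u$ if $|Z_u(\gamma(t))-Z_u(z)|\le2Y_u(z)$.

\begin{definition}
Consider a hybrid at time $s$ and a scale $y$. Let $s\le u\le t\le\min(T,s+N^5y^2)$, and let $z\in D_u$ satisfy $d_u(z)\ge\delta$ and $Y_u(z)\ge y_*$. The triple $(u,t,z)$ is \emph{admissible} in each of the following cases.
\begin{enumerate}
\item[(i)] $u<t$ and $|z-\gamma(t)|\le d_u(z)/100$.
\item[(ii)] For some $j\le M$ we have $u\in\ell_j\IZ$ and $\ell_j\le t-u\le N^5\ell_j$. Moreover $Y_u(z)\le N^{C_1}\sqrt{t-u}$, and $\gamma(t)$ lies under $z$.
\item[(iii)] $u=t$, and $z$ is a gate of height at most $N^2y$.
\end{enumerate}
Here $C_1$ is a large absolute constant. The \emph{value} of the triple is $\sqrt{t-u}\,d_u(z)/Y_u(z)$ in cases (i) and (ii), and $d_u(z)$ in case (iii). Let $\Lambda$ be the supremum of the values.
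\end{definition}

For an active block $I$, let $\gamma^+,\gamma^0,\gamma^-$ be the curves of $X_I^+,X_I^0,X_I^-$. Let $\Lambda_I$ be the largest of their functionals at scale $y_I$, where $X_I^+$ is regarded as a hybrid at time $s'$ and the others as hybrids at time $s$. If $I$ is a leaf, include also in $\Lambda_I$ the numbers $r(t,y)$ of the LERW for $t\in I$ and $y_*\le y\le N^2y_I$.

\begin{lemma}[Stability]\label{stab}
Let $I$ be active and $t\le T$. Each of the following distances is $\preceq\delta+\epsilon_I\Lambda_I$:
\begin{enumerate}
\item[(a)] $|\gamma^0(t)-\gamma^-(t)|$, if $I$ is split and $0<t-s\le2Ny_I^2$;
\item[(b)] $|\gamma^+(t)-\gamma^-(t)|$, if $I$ is not a root and $2Ny_I^2\le t-s\le N^5y_I^2$;
\item[(c)] $|\gamma^+(t)-\gamma^-(t)|$, if $I$ is a leaf and $0<t-s\le2Ny_I^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (c), each of the two points is within $\delta+L\Lambda_I+L\delta$ of its gate of height $N^2y_I$. By (C4), both gates are within $O(r(s,N^2y_I))$ of the common gate at time $s$. Since $\epsilon_I>N^{-C_0-5}$ for a leaf, this suffices.

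In cases (a) and (b), put $X=X_I^-$, let $\tilde X$ be the other path, and let $\psi=X-\tilde X$. By Proposition~\ref{chain},
\[
|\psi(u)-\psi(t)|\le\epsilon'\sqrt{t-u}\quad(s\le u\le t),\qquad\epsilon'\preceq\epsilon_I .
\]
Choose times $s=u_0<\dots<u_k=t$ as follows. In (b), the only intermediate time is the end of the window. In (a), the intermediate times are the largest multiples of $\ell_j$ not exceeding $t-\ell_j$, for $1\le j\le M$, as far as they exceed $s$. Put
\[
h_j=2\sup_{[u_{j-1},t]}|\psi-\psi(t)| .
\]
Then $k\lesssim1$ and $h_k\le y_*$. For $j<k$ we have $h_j\le1$ and $h_j\preceq\epsilon'\sqrt{t-u_j}$.

Let $u$ decrease from $t$ to $s$. We maintain points $p\in D_u$ and $\tilde p\in\tilde D_u$ with
\begin{equation}\label{match}
g_u(p)-X_t=\tilde g_u(\tilde p)-\tilde X_t .
\end{equation}
They are joined to $\gamma(t)$ and $\tilde\gamma(t)$, inside the respective domains, by paths of length at most $E$. We start at the gates of height $y_*$, with $E=\delta$. The common height $Y$ of the two points will only increase, and it stays below $O(T)$.

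\emph{Flow.} On $[u_{j-1},u_j]$, suppose $Y\ge h_j$. Keep $\tilde p$ fixed and define $p$ by \eqref{match}. The two Loewner vector fields differ by $\lesssim|\psi(u)-\psi(t)|/|\sin(\tilde Z/2)|^2$, while $|\partial_u\log Y|\gtrsim1/|\sin(\tilde Z/2)|^2$. So by (C1),
\[
|\partial_up|\lesssim|\psi(u)-\psi(t)|\,\frac{d_u(p)}Y\,|\partial_u\log Y| .
\]
If $d_u(p)\ge100E$, then $(u,t,p)$ is admissible of type (i), and the speed is $\lesssim\epsilon'\Lambda_I|\partial_u\log Y|$. Otherwise the speed is $\lesssim Eh_j|\partial_u(1/Y)|$, and $\int h_j|d(1/Y)|\le1$. By Gr\"onwall's inequality, $E$ increases to at most $C(E+L\epsilon'\Lambda_I)$.

\emph{Lift.} At an intermediate time $u_j$, if $Y<h_j$, move both points vertically up to height $h_j$. Let $z$ be a point of either segment with $d_{u_j}(z)\ge KE$, where $K$ is a large constant. By (C2), the corresponding point of the curve lies under $z$. So the triple is admissible of type (ii), and
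\[
d_{u_j}(z)\le\Lambda_Ih_j/\sqrt{t-u_j}\preceq\epsilon'\Lambda_I .
\]
The segments have hyperbolic length $O(\log1/\delta)$. Hence $E$ increases to at most $L(E+N^C\epsilon'\Lambda_I)$.

There are boundedly many steps, and each multiplies $E$ by at most $L$. So at time $s$ we have $E\preceq\delta+\epsilon'\Lambda_I$. There $g_s=\tilde g_s$, and the images of $p$ and $\tilde p$ differ by $|\psi(t)|\le Y/2$. By the same two cases as in the flow, $|p-\tilde p|\lesssim E+\epsilon'\Lambda_I$.
\end{proof}

\subsection{Moments of the Functional}

A dyadic square $Q$, with center $z_Q$ and side $R_Q\ge\delta/100$, is \emph{Whitney at time $s$} if $10R_Q\le d_s(z_Q)\le100R_Q$. Let $\cQ(s,y)$ be the set of such squares with
\[
Y_s(z_Q)\ge y_*/2,\qquad|Z_s(z_Q)|\le N^{C_2}y ,
\]
where $C_2$ is a large absolute constant. Fix also a large constant $A$. The hybrid at time $s$ \emph{enters} $Q$ if $AY_s(z_Q)\ge1$, or if after time $s$ it meets the half-disc of radius $AY_s(z_Q)$ centered at $\Re Z_s(z_Q)$. By Lemma~\ref{hit},
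\begin{equation}\label{enter}
\IP(Q\text{ is entered}\mid\cF_s)\lesssim S_s(z_Q)^3 .
\end{equation}

\begin{lemma}\label{moment}
The point $z$ of an admissible triple lies in an entered square $Q\in\cQ(s,y)$. Let $\Lambda_Q$ be the supremum of the values of triples with $z\in Q$. On the event fixed at the start of this section,
\[
\IE\bigl[\Lambda_Q^{5/2}\mathbf 1_{\{\Lambda_Q\ge\delta\}}\mid\cF_s\bigr]\preceq S_s(z_Q)^{1/2}R_Q^{5/2}.
\]
\end{lemma}

\begin{proof}
In all three cases $\gamma(t)$ lies under $z$ at time $u$. Heights and distances to the boundary decrease in time, and $|Z_s(z)|\preceq y$ by (C4). So $z$ lies in some $Q\in\cQ(s,y)$. If $Q$ were not entered, $g_u\circ g_s^{-1}$ would extend conformally by reflection to the full disc of radius $AY_s(z_Q)$. Koebe's theorem would then give $|Z_u(\gamma(t))-Z_u(z)|\ge cA\,Y_u(z)$, which is false for large $A$.

Values of type (iii) are $\lesssim R_Q$, so \eqref{enter} handles them. Consider a triple of type (i) or (ii) with value at least $\lambda$. Let $Q'\ni z$ be Whitney at time $u$, so that $R_{Q'}\lesssim R_Q$. Choose a dyadic $y'$ with $y'^2\le t-u<4y'^2$. Then
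\[
Y_u(z_{Q'})\le h:=CR_{Q'}y'/\lambda .
\]
Since $Y_u(z)\ge y_*$, there are $O(\log1/\delta)$ possible values of $y'$. Fix $Q'$ and $y'$.

For type (i), stop at the first time $u_0\ge s$ with $Y_{u_0}(z_{Q'})\le h$. In $D_{u_0}$ the point $\gamma(t)$ is at bounded hyperbolic distance from $z_{Q'}$. So the curve meets a known half-disc of radius $O(h)$ after time $u_0+y'^2$. By Lemma~\ref{hit} this has probability $\preceq(h/y')^3\asymp(R_{Q'}/\lambda)^3$.

For type (ii), the same bound holds at each time $u\in\ell_j\IZ$ at which $y_*/2\le Y_u(z_{Q'})\le h$ and $|Z_u(z_{Q'})|\preceq\ell_j^{1/2}$. By the last assertion of (C4), the number of such times is $\preceq1$.

Summing over $y'$ and $Q'$ gives the bound $\preceq(R_Q/\lambda)^3$. Together with \eqref{enter},
\[
\IP(\Lambda_Q\ge\lambda\mid\cF_s)\preceq\min\bigl(S_s(z_Q),R_Q/\lambda\bigr)^3\le S_s(z_Q)^{1/2}(R_Q/\lambda)^{5/2}.
\]
Integrate over $\delta\le\lambda\le\delta^{-C}$.
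\end{proof}

\section{Bottlenecks of Loop-Erased Random Walk}\label{sec:neck}

We now estimate the geometry of the lattice path. In this section $h(x)$ is the probability that the walk from $x$ hits $0$ before the boundary. The probability of an event for the conditioned walk is its probability for the unconditioned walk, intersected with the event of reaching $0$, divided by the value of $h$ at the starting vertex. The \emph{running loop-erasure} at a given time is the loop-erasure of the walk up to that time.

\subsection{Returns and Box Counts}

\begin{lemma}\label{return}
In any grid domain containing $B(0,4r)$, with $r\ge C\delta$, the probability that $\gamma^\delta$ leaves $B(0,R)$ after entering $B(0,r)$ is $\lesssim r/R$.
\end{lemma}

\begin{proof}
A visit of the unconditioned walk lasts from an entrance into $B(0,r)$ until the next exit from $B(0,2r)$. Each visit hits $0$ with probability $\gtrsim1/\log(r/\delta)$. So the expected number of visits is $\lesssim h(v_0)\log(r/\delta)$.

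On the event in question, the following happens at the end of some visit. The running loop-erasure, up to its first entrance into $B(0,r)$, is never hit again, while the walk goes out to distance $R$, comes back, and hits $0$. By (R1), used twice, this has conditional probability $\lesssim(r/R)/\log(r/\delta)$.
\end{proof}

\begin{lemma}\label{boxes}
For $\delta N^{-2}\le R\le J$, the expected number of squares of side $R$ in a grid that meet $\gamma^\delta\cup\partial D$ is $\preceq R^{-5/4}$.
\end{lemma}

\begin{proof}
Suppose that the curve has just entered $B(z,r)$, and that $B(z,2r)\subset D\setminus\{0\}$. We claim that it goes on to enter $B(z,r/K)$ with conditional probability at most $CK^{-3/4}$, provided $r\ge C(K)\delta$.

Let $D'$ be the current domain and $v$ the starting vertex. For LERW with target $o$, the probability of an initial segment $\Gamma$ followed by a vertex $v'$ is
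\[
w(\Gamma)\,G_{D'\setminus\Gamma}(v',o)/G_{D'}(v,o),
\]
where $w(\Gamma)$ does not depend on $o$. Let $q(x)$ be the hitting distribution, in $D'$ and from $0$, of the lattice circle of radius $r/4$ about $z$. For $v'$ inside that circle,
\[
G_{D'\setminus\Gamma}(v',0)\le\sum_xq(x)G_{D'\setminus\Gamma}(v',x),\qquad\sum_xq(x)G_{D'}(v,x)\le G_{D'}(v,0).
\]
So it suffices to prove the claim for targets $x$ on the circle.

For such a target, $\phi_x(z)$ lies in a fixed compact subset of the punctured disk. Radial SLE$_2$ comes within distance $\varrho$ of such a point with probability $\lesssim\varrho^{3/4}$ \cite[Theorem 1]{MZ}. The driving term of LERW converges to that of SLE$_2$ on bounded time intervals, uniformly over grid domains of large inner radius \cite{LSW}. The proof there is conditional on an initial segment, so the starting edge may be prescribed. If the SLE avoids a closed disc up to a given time, Carath\'eodory convergence shows that the LERW avoids a smaller one. Lemma~\ref{return} controls the remaining part of the curve. This proves the claim.

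Iterate the claim, with $K$ large in terms of $\nu$. This gives
\[
\IP\bigl(\gamma^\delta\cap B(z,R)\ne\emptyset\bigr)\preceq\bigl(R/\dist(z,\partial D\cup\{0\})\bigr)^{3/4}.
\]
A Whitney square of $D\setminus\{0\}$ of side $R'\ge R$ therefore contributes $\preceq(R'/R)^{5/4}$. By the perimeter bound there are $O(1/R')$ such squares, and $O(1/R)$ grid squares lie within $O(R)$ of $\partial D\cup\{0\}$.
\end{proof}

\subsection{Main Estimate for Bottlenecks}

Let $\bB$ be a disc of radius $R$, at distance at least $\sqrt NR$ from $0$. A \emph{bottleneck} in $\bB$ consists of a time $s$, a crosscut $\sigma\subset\bB$ of $D_s$, and a point $z$ at distance at least $\sqrt NR$ from $\bB$, such that $\sigma$ separates both $z$ and the tip from $0$. Put $\rho=\max(\delta,\diam\sigma)$ and
\[
\Xi(\bB)=\sup_{\text{bottlenecks}}S_s(z)^{1/2}(R/\rho)^{5/4}.
\]

\begin{proposition}\label{neck}
$\IE\,\Xi(\bB)\preceq\IP\bigl(100\bB\text{ meets }\gamma^\delta\cup\partial D\bigr)$.
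\end{proposition}

\begin{proof}
Bottlenecks with $\rho\ge R/N^2$ contribute $\preceq1$, and they exist only on the event on the right. So fix a dyadic value of $\rho<R/N^2$. Fix also the component $V$ of $D\cap10\bB$ containing $\sigma$. By the John condition there are $O(1)$ choices of $V$.

\textsc{Step 1: geometry.} By the John condition, $\sigma$ is not a crosscut of $D$. Let $k\le s$ be the last time at which the curve touches $\overline\sigma$. Let $\Gamma$ be the curve up to the last vertex $w$ reached by time $k$, and extend $\sigma$ to $w$ along the partial edge. Then $\sigma$ is a crosscut of $D\setminus\Gamma$ of diameter $O(\rho)$, ending at the tip $w$. It divides $D\setminus\Gamma$ into a part $\cO\ni0$ and a \emph{chamber} $\cC$, which contains $z$ and so has diameter at least $\sqrt NR$. We call any such pair $(\Gamma,\sigma)$, with $\sigma\subset V$ and $w$ within $\delta$ of $\bB$, a \emph{neck}.

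In a neck, $\Gamma$ has been outside $3\bB$, and the other end of $\sigma$ lies on the \emph{old part}. By this we mean the union of $\partial D$ and of $\Gamma$ up to its last vertex outside $3\bB$. Indeed, otherwise the chamber would be enclosed by a loop in $3\bB$, or cut off by a crosscut of $D$ in $3\bB$.

Let $q$ be the least dyadic number exceeding both $N\rho$ and $4\diam(\gamma^\delta[k,s]\cup\sigma)$, or $R$ if that is smaller. If $q>2N\rho$, then after $w$ the curve travels to distance $\gtrsim q$ and comes back to $\sigma$, which it must cross to reach $0$.

Let $K$ be a large constant, and consider the radii $r_i=qK^i\le R$. Let $\theta_\cC(r)$ and $\theta_\cO(r)$ be the angular measures of $\cC$ and $\cO$ on $\partial B(w,r)$. Put
\[
a_i=\exp\Bigl(-\pi\int_{4r_i}^{r_{i+1}/4}\frac{dr}{r\,\theta_\cC(r)}\Bigr),\qquad\alpha(\Gamma,\sigma)=\prod_{i\ge1}a_i ,
\]
and define $b_i$ like $a_i$, with $\theta_\cO$. Tsuji's inequality \cite[Theorem III.67]{Tsu} says that Brownian motion crosses an annulus of radii $r<r'$, inside an open set containing none of the intermediate circles, with probability at most $C\exp(-\pi\int_{2r}^{r'/2}d\varrho/(\varrho\,\theta(\varrho)))$.

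If $q<R$, there is a path in $D_s$ from the tip to $0$ that runs along $\gamma^\delta[k,s]$ to $\sigma$ and then stays in $\cO$. To hit it, Brownian motion from $z$ must reach $B(w,q)$ inside $\cC$. So (C5) gives
\begin{equation}\label{Salpha}
S_s(z)\lesssim\alpha(\Gamma,\sigma),
\end{equation}
which is trivial if $q=R$. Since $\theta_\cC+\theta_\cO\le2\pi$, the Cauchy--Schwarz inequality gives
\[
\frac\pi{2\theta_\cC}+\frac\pi{\theta_\cO}\ge\frac12\Bigl(1+\frac1{\sqrt2}\Bigr)^2>1.45 .
\]
Hence $a_i^{1/2}b_i\lesssim K^{-1.45}$, with an absolute constant.

\textsc{Step 2: escape from a neck.} Let $h_\Gamma\le h$ be the probability of hitting $0$ before $\Gamma\cup\partial D$. Let $m_i$ be its maximum over the vertices of $V\cap\cO$ just outside $B(w,r_i)$. By the maximum principle, $m_i$ also bounds $h_\Gamma$ on $V\cap B(w,r_i)$ and on the chamber. In particular $m_{i-1}\le m_i$.

Run the walk from radius $r_i$ until it reaches radius $r_{i-1}$ or $r_{i+1}$; it stays in $\cO$. As $q\ge N\delta$, the invariance principle and (R1) bound its probability of reaching $r_{i+1}$ by that of Brownian motion reaching $r_{i+1}/2$, plus $K^{-2}$. Thus
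\[
m_i\le(Cb_i+K^{-2})\,m_{i+1}+CK^{-1/2}m_{i-1}.
\]
For large $K$ this gives $m_i\le a_i^{-1/2}K^{-5/4}m_{i+1}$. Multiply these inequalities and use (R1) between the radii $\rho$ and $q$. For $x\in V$ within $O(\rho)$ of $w$, we obtain
\begin{equation}\label{escape}
h_\Gamma(x)\lesssim(\rho/q)^{1/2}\,\alpha(\Gamma,\sigma)^{-1/2}(q/R)^{5/4}\max_Vh .
\end{equation}

\textsc{Step 3: attempts.} If $100\bB\subset D$, condition on the curve up to its first entrance into $100\bB$, and add this part to the boundary. Otherwise do not condition. In both cases let $v$ be the starting vertex, and run the unconditioned walk from $v$.

An \emph{attempt} starts when the running loop-erasure has a neck at its tip, and it ends when the walk has moved a distance $C'\rho$, for a large constant $C'$. The next attempt is sought after that. An \emph{arrival} is a visit to $V\cap2\bB$ such that the walk has been outside $3\bB$ since the previous such visit, or since the start. Let $m$ be the probability of at least one arrival. The boundary meets $100\bB$, so the expected number of arrivals is $\lesssim m$.

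In each attempt, with probability bounded below, the walk makes a circuit and hits the old part. Then it is either killed, or it erases a vertex outside $3\bB$. In the second case it erases everything that was added during the excursion from $V\cap2\bB$ that created this vertex. This can happen only once for each excursion, and each such excursion ends with an arrival. Also, the first attempt follows an arrival. Hence the expected number of attempts is $\lesssim m$.

Fix $q$ and a dyadic number $\alpha$. Suppose that the final path has a bottleneck with parameters $\rho,q$ and with $\alpha(\Gamma,\sigma)\ge\alpha$. The last visit of the walk to $w$ falls within some attempt. At the end of that attempt, $\Gamma$ is an initial segment of the running loop-erasure. Let $\Gamma'$ be the shortest initial segment that has a neck with value at least $\alpha$ and with tip in the disc of this attempt. It is determined at the end of the attempt, and $\Gamma'\subset\Gamma$.

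The rest of the walk avoids $\Gamma'$ and reaches $0$. If $q>2N\rho$, it first travels to distance $\gtrsim q$ and returns to within $O(\rho)$ in $V$. By (R1) this costs a factor $\lesssim\rho/q$. By \eqref{escape} for $\Gamma'$, the conditional probability of all this is
\[
\preceq(\rho/q)^{3/2}\alpha^{-1/2}(q/R)^{5/4}\max_Vh\le\alpha^{-1/2}(\rho/R)^{5/4}\max_Vh .
\]
So for the conditioned walk such a bottleneck has probability
\begin{equation}\label{neckprob}
\preceq\alpha^{-1/2}(\rho/R)^{5/4}\cdot m\max_Vh/h(v).
\end{equation}

\textsc{Step 4: the last factor is bounded.} If $100\bB\subset D$, then $m\max_Vh\lesssim m\min_{2\bB}h\le h(v)$ by Harnack's inequality.

Otherwise $v=v_0$. On the vertical line above a point of $V$, take a vertex $z'$ at which $d_0$ first reaches a large constant multiple of $R$. By (C2), $\phi_{z'}(V)$ is at distance $\gtrsim1$ from $\phi_{z'}(0)$. By the H\"older estimate for John domains \cite[\S5.2]{Pom}, $|\phi_{z'}(x)-\phi_{z'}(v)|\gtrsim1$ for all $x\in V$ with $|x-v|\ge R/10$. Lemma~\ref{carleson} gives $\max_Vh\lesssim h(z')$, and $G(v,x)\lesssim G(v,z')$ for these $x$.

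Choose an annulus of width $R/10$ in $3\bB\setminus2\bB$ at distance at least $R/10$ from $v$. Let $\chi\ge0$ be a smooth cutoff supported in it and equal to $1$ near its middle circle. An arrival crosses this circle in $V$. By Dynkin's formula,
\[
m\le\sum_{x\in V}G(v,x)|\Delta\chi(x)|\lesssim G(v,z').
\]
Finally, $G(v,z')$ is comparable to the probability of hitting $B(z',d_0(z')/2)$. By Harnack's inequality, $G(v,z')h(z')\lesssim h(v)$.

To conclude, combine \eqref{Salpha} with \eqref{neckprob} and sum over the dyadic values of $\rho$, $q$ and $\alpha\ge\delta^3$. Smaller values of $\alpha$ contribute $O(1)$ to $\Xi$.
\end{proof}

For $Q$ Whitney at time $s$, put $\rho_s(Q)=\max\bigl(\delta,\ \bar r(s,\min(1,|Z_s(z_Q)|))\bigr)$. For an integer $n<T$ and $R\ge e^{-n}$, define
\[
\Psi_n(R)=\sum_{Q\subset B(0,R)}R_Q^{5/2}\,\sup_s\ S_s(z_Q)^{1/2}\rho_s(Q)^{-5/4},
\]
where the supremum is over the times $s\in[n,n+1]$ at which $Q$ is Whitney.

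\begin{proposition}\label{Psi}
$\IE\,\Psi_n(R)\preceq1+R^{5/2}e^{5n/4}$.
\end{proposition}

\begin{proof}
The sum of $R_Q^{5/2}$ over the dyadic squares in a disc of radius $\varrho$ is $\lesssim\varrho^{5/2}$. This handles the terms with $\rho:=\rho_s(Q)\ge ce^{-n}$.

For the other terms, (C3) gives a crosscut $\sigma$ of diameter $\lesssim\rho$ that separates $z_Q$ and the tip from $0$. Let $w$ be one of its endpoints, so that $|w|\gtrsim e^{-n}$. Let $R_*\ge\rho$ be the least dyadic number with $Q\subset B(w,R_*)$, and choose a dyadic $R'\asymp\min(R_*,|w|)/N$. Let $\bB$ be the disc of radius $R'$ centered at the point of $(R'/10)\IZ^2$ nearest to $w$. Either $\rho\ge R'/N$, or $(s,\sigma,z_Q)$ is a bottleneck in $\bB$. In both cases
\[
S_s(z_Q)^{1/2}\rho^{-5/4}\preceq R'^{-5/4}\bigl(\Xi(\bB)+\mathbf 1_{\{\bB\text{ meets }\gamma^\delta\cup\partial D\}}\bigr).
\]

If $R_*\le|w|$, then $Q$ is within $O(NR')$ of $\bB$. By Proposition~\ref{neck} and Lemma~\ref{boxes}, these terms have expectation $\preceq R'^{5/2}R'^{-5/4}R'^{-5/4}=1$ for each $R'$. If $R_*>|w|$, the number of possible discs is $\preceq1$, and $R'^{-1}\preceq e^n$. These terms have expectation $\preceq R^{5/2}e^{5n/4}$.
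\end{proof}

\section{Proof of Main Theorem}

\subsection{The Upper Bound}

\begin{proof}[Proof of Theorem~\ref{main}(i)]
Let $\gamma$ be the curve of the final path in Proposition~\ref{chain}. It is radial SLE$_2$. By Lemmas~\ref{hit} and~\ref{return}, the suprema of $|\gamma(t)|$ and $|\gamma^\delta(t)|$ over $t\ge T$ have expectations $\preceq e^{-T}\le\delta^{1/2}$. It remains to treat $t\le T$.

\emph{Step 1: few changes matter for each $t$.} Blocks with $s\ge t$ do not move the point at time $t$. Call an active block \emph{near} if $0<t-s\le2Ny_I^2$. Every root with $s<t$ is near, and the parent of a near block is near. There are $\preceq1$ near blocks, and they have $\preceq1$ children.

The part of the chain that matters therefore consists of $\preceq1$ steps. Each is the correction of a near split block, the replacement at a near leaf, or the whole processing of a block that is not near but has a near parent. These are the three cases of Lemma~\ref{stab}. Hence
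\begin{equation}\label{sup}
\sup_{t\le T}|\gamma^\delta(t)-\gamma(t)|\preceq\delta+\max_{n<T}\mathcal M_n,\qquad
\mathcal M_n:=\max_{\text{active }I\subset[n,n+1]}\epsilon_I\Lambda_I .
\end{equation}

\emph{Step 2: a moment bound.} Let $\cR_n\ge e^{-n}$ be the least dyadic radius such that $B(0,\cR_n)$ contains two families of squares. The first consists of the squares of Lemma~\ref{moment} entered by the paths of the active blocks in $[n,n+1]$. The second consists of the Whitney squares containing gates of the LERW at times in $[n,n+1]$. We claim that
\begin{equation}\label{mom}
\IE\bigl[\mathcal M_n^{5/2};\ \cR_n\le R\bigr]\preceq\delta^{5/4}\bigl(1+R^{5/2}e^{5n/4}\bigr).
\end{equation}

Let $s$ be either endpoint of an active block $I$, and let $Q\in\cQ(s,y_I)$. By (C1) and (C4), $\epsilon_I^{5/2}\preceq\delta^{5/4}\rho_s(Q)^{-5/4}$. By the last assertion of (C4), a given $Q$ arises in this way for $\preceq1$ blocks, since its height stays above $y_*/2$. Bound the maximum by the sum over $I$ and $Q$, and apply Proposition~\ref{chain}(a) and Lemma~\ref{moment}. The result is $\preceq\delta^{5/2}+\delta^{5/4}\IE\Psi_n(R)$.

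The gates of the LERW that were included in $\Lambda_I$ for a leaf lie in squares with $S\asymp1$ and $\rho_s(Q)\preceq\delta$. So their contribution to $\mathcal M_n^{5/2}$ is also $\preceq\delta^{5/2}+\delta^{5/4}\Psi_n(R)$. Proposition~\ref{Psi} now gives \eqref{mom}.

Only the roots with $n<T_0$ affect the interval $[0,T_0]$. So \eqref{sup} and \eqref{mom}, with $R=2J$, prove the $L^{5/2}$ bound.

\emph{Step 3: distant squares are rarely entered.} We claim that
\begin{equation}\label{far}
\IP(\cR_n>R)\preceq e^{-n}/R .
\end{equation}
Let $R_1=\max(e^{-n},\sup_{t\ge n}|\gamma^\delta(t)|)$. By Lemma~\ref{return}, $\IP(R_1>\varrho)\lesssim e^{-n}/\varrho$. For $s\ge n$, the rest of the LERW joins the tip to $0$ inside $\overline B(0,R_1)$. So (C5) and Beurling's estimate give
\[
S_s(z)\lesssim(R_1/|z|)^{1/2}.
\]
In particular all gates lie within $O(R_1)$ of $0$.

Suppose that $R_1\le R/N$, and that an entered square of $\cQ(s,y)$ is not contained in $B(0,R)$. Follow the vertical line above it up to height $\min(1,N^{C_2}y)$, where it is within $O(R_1)$ of $0$. This line has hyperbolic length $O(\log1/\delta)$. So it meets a Whitney square of side at least $R/N$ in the annulus $\{R/4<|z|<R/2\}$. After an increase of the constants $A$ and $C_2$, that square is also an entered square of $\cQ(s,y)$.

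There are $\preceq1$ such dyadic squares, and each arises for $\preceq1$ blocks. By \eqref{enter}, the probability that one of them is entered is $\preceq\IE\min(1,R_1/R)^{3/2}\lesssim e^{-n}/R$. This proves \eqref{far}.

\emph{Step 4: conclusion.} By H\"older's inequality, \eqref{mom} and \eqref{far},
\[
\IE\bigl[\mathcal M_n;\ \cR_n=R\bigr]\preceq\delta^{1/2}\bigl(1+Re^{n/2}\bigr)\bigl(e^{-n}/R\bigr)^{3/5}\lesssim\delta^{1/2},
\]
because $e^{-n}\le R\lesssim1$. Sum over the $O(\log^21/\delta)$ pairs $(n,R)$ and use \eqref{sup}. The expected supremum is $\preceq\delta^{1/2}$. Since $\nu$ can be taken arbitrarily small, (i) follows.
\end{proof}

\subsection{The Lower Bound}

\begin{proof}[Proof of Theorem~\ref{main}(ii)]
Round $1$ and $\frac12$ to multiples of $\delta$, and let
\[
D=(-1,1)^2\setminus\bigl([\tfrac12,1]\cup[\tfrac12,\tfrac12+i\delta]\bigr).
\]
This is a slit square whose slit ends in a hook of one edge. It belongs to $\mathcal D_J$ for an absolute $J$. The vertex $\frac12+\delta+i\delta$ is the end of two starting edges $a$ and $a'$, which come from $\frac12+i\delta$ and $\frac12+\delta$. The two loop-erased walks have the same law apart from their first edge. The boundary arc between the two prime ends lies within $O(\delta)$ of the tip of the slit, and its harmonic measure from $0$ is $\asymp\delta^{1/2}$. So their images under $\phi_0$ differ by an angle $\vartheta\asymp\delta^{1/2}$.

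Fix a small $c_0$. For $|\zeta|=1-2c_0$ and a compact set $\Gamma\subset\overline D$, put
\[
F_\zeta(\Gamma)=\min\bigl(c_0,\ \dist(\zeta,\phi_0(\Gamma\cap D))\bigr).
\]
By Koebe's theorem, $F_\zeta$ is Lipschitz for the Hausdorff distance, uniformly in $\delta$. It has the same expectation for the two loop-erased walks.

For SLE$_2$, its expectation is a Lipschitz function $U$ of the angle between $\zeta$ and the starting point, and $U$ does not depend on $\delta$. The curve crosses the circle of radius $1-2c_0$, so the average of $c_0-U$ is at least $cc_0^2$. By Lemma~\ref{hit}, $c_0-U(\pi)\le Cc_0^4$. Thus $U$ is not constant if $c_0$ is small. Telescoping in steps of $\vartheta$, we find an angle $x$ with $|U(x+\vartheta)-U(x)|\ge c\vartheta$.

Choose $\zeta$ accordingly. The expectations of $F_\zeta$ for SLE$_2$ from $a$ and from $a'$ then differ by at least $c\delta^{1/2}$. For one of the two edges, the expectations for LERW and for SLE$_2$ must differ by at least half of this. As $F_\zeta$ is Lipschitz, (ii) follows.
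\end{proof}

\end{document}
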